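\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\def\Z{{\bf Z}}
\def\R{{\bf R}}
\def\G{{\cal G}}
\def\F{{\cal F}}
\def\B{{\cal B}}
\def\JJ{{\cal J}}
\def\P{{\bf P}}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\Ga{\Gamma}
\def\d{\delta}
\def\e{\varepsilon}
\def\k{\kappa}
\def\s{\sigma}
\def\L{\Lambda}
\def\O{\Omega}
\def\dist{{\rm dist}}
\def\Per{{\rm Per}}
\def\la{\langle}
\def\ra{\rangle}
\def\pf{\noindent{\sl Proof}. }
\def\qed{ $\Box$\medskip}

\begin{document}
\title{\bf Corridors and number of phases\\ in the 2D long-range Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
We prove that the Ising ferromagnet on $\Z^2$ with couplings $|x-y|^{-\a}$ has exactly two extremal Gibbs measures, for every $\a>2$ and every temperature below the critical one. This extends the Aizenman--Higuchi theorem to all summable power laws, including those with infinite surface tension. Circuits of constant spin are replaced by random corridors which shrink to microscopic width where they cross an interface. The configuration inside such a corridor can be translated at bounded cost.
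\end{quote}

\section{Introduction}

In two dimensions, an interface between the phases of an Ising ferromagnet should fluctuate too much to survive in infinite volume. For nearest-neighbor couplings this was proved by Aizenman \cite{Aiz} and Higuchi \cite{Hig}, following Russo \cite{Rus}. Georgii and Higuchi \cite{GH} found a short proof and carried it over to other planar lattices. Our subject is the same question for the long-range model.

\medskip\noindent
{\bf Theorem}. {\em Consider the Ising model on $\Z^2$ with couplings $|x-y|^{-\a}$ and no external field. For all $\a>2$ and $\b>\b_c(\a)$, every Gibbs measure is a mixture of $\mu^+$ and $\mu^-$.}

\medskip\noindent
The proof in \cite{GH} depends on planarity, as do the later results \cite{CV,CDIV,GM}. For the long-range model, Raoufi \cite{Rao} identified the translation invariant Gibbs measures. Coquille, van Enter, Le Ny and Ruszel \cite{CELR} showed that the horizontal Dobrushin boundary condition produces no extremal interface state. They noted that the theory of Dobrushin and Shlosman \cite{DS} covers $\a>3$ at very low temperature, and they left the full description as an open problem. For $2<\a\le3$ it was not known at any $\b>\b_c$. In that range the energy of an interface grows faster than its length, and moving the boundary condition by one step can change the energy by an unbounded amount.

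We surround the origin by a random annulus, called a corridor. At distance $r$ from the interfaces its width is of order $r$. We then translate the spins it encloses by one step and resample the corridor. As in Pfister's argument for continuous symmetries \cite{Pfi}, we do this in two opposite directions. The sum of the two costs is a second difference, to which scale $r$ contributes about $r^{2-\a}$. This is summable over dyadic scales precisely when $\a>2$, and bounded cost forces an extremal state to equal its translate, as in \cite{BLP}. Three ingredients are needed.
\begin{itemize}
\item[--] {\em Giant random clusters in boxes, for all $\b>\b_c$} (Section \ref{boxes}). For short-range models this is the theory of Pisztora \cite{Pis} and Bodineau \cite{Bod}; see also \cite{Sev}. The use of weak boundary fields comes from these works and from \cite{FP}.
\item[--] {\em Decay of truncated correlations in a corridor} (Section \ref{decay}). We use random currents and backbones \cite{Aiz2}. Nearest-neighbor counterparts are in \cite{DGR,GPPS}; the latter also uses sprinkling.
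\item[--] {\em Existence of corridors} (Section \ref{exist}). For $\a<3$ this rests on the classification of planar nonlocal minimal sets by Savin and Valdinoci \cite{SV}. Such sets were related to Ising ground states in \cite{CDV}.
\end{itemize}
Section \ref{inv} puts these together. The appendix contains two estimates for the borderline exponent $\a=3$.

\section{Set-up and basic facts}

We fix $\a>2$ and $\b>\b_c$ and write $J_{xy}=\b|x-y|^{-\a}$, $J(X,Y)=\sum_{x\in X,y\in Y}J_{xy}$ and $[x]=1+|x|$. Discs are denoted by $\B(x,r)$. A site is identified with the unit square around it. An {\em $\ell$-box} $B$ is an $\ell\times\ell$ square of sites, and $\bar\s_B$ is its average spin. Sides and scales are powers of $2$ unless a construction prescribes otherwise. The quantity $J(B,B^c)$ is of order
\[
\k(\ell)=\ell^{4-\a}\ \ (\a<3),\qquad \ell\log\ell\ \ (\a=3),\qquad \ell\ \ (\a>3).
\]
Constants $c,C$ depend on $\a,\b$ and on the fixed parameters of the statement at hand. A quantity is {\em negligible} in $\ell$ if it is $O(\ell^{-k})$ for every $k$. A {\em ferromagnet} is a finite Ising model with nonnegative couplings and fields. We use the following facts.

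\smallskip
$\bullet$ The set $\G$ of {\em Gibbs measures} consists of the mixtures of its extremal elements, and distinct extremal elements are mutually singular \cite{Gii}. The Gibbs distribution in $\L$ with boundary condition $\omega$ is $\mu_\L^\omega$.

$\bullet$ {\em Raoufi's theorem} \cite[Theorem 1, Corollary 1]{Rao}: every translation invariant $\mu\in\G$ is a mixture of $\mu^+$ and $\mu^-$, and $m=\mu^+(\s_0)>0$ is continuous in $\b>\b_c$. Also, $m$ is the limit of the magnetization in a field $h\downarrow0$.

$\bullet$ The {\em GKS and FKG inequalities}. By FKG \cite{New}, if flipping $\s_u$ changes $F$ and $F'$ by at most $2a_u$ and $2a'_u$, then, for fields of any sign,
\begin{equation}\label{newman}
|\la F;F'\ra|\le\sum_{u,z}a_ua'_z\la\s_u;\s_z\ra ,
\end{equation}
where the semicolon denotes covariance.

$\bullet$ {\em Lebowitz's inequality} \cite{Leb}: if the ferromagnet $\la\cdot\ra'$ has smaller couplings and fields than $\la\cdot\ra$, then
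\begin{equation}\label{leb}
\la\s_x\s_y\ra-\la\s_x\s_y\ra'\ge|\la\s_o\s_x\ra\la\s_o\s_y\ra'-\la\s_o\s_x\ra'\la\s_o\s_y\ra| .
\end{equation}

$\bullet$ The {\em Lee--Yang theorem}: when all fields have positive real part, $\la\s_x\ra$ is analytic in the fields and has positive real part.

$\bullet$ The {\em random-cluster representation} \cite{Gri}. Given the spins, each edge $xy$ with $\s_x=\s_y$ is independently {\em open} with probability $1-e^{-2J_{xy}}$. Clusters always refer to open edges, and {\em $B$-clusters} use only edges within $B$. In a ferromagnet, given the edges, the clusters have independent signs, and a cluster with total field $h$ is positive with probability $e^h/(2\cosh h)$. Given the other edges, the edges in $B$ dominate those of the free measure on $B$, and $xy$ is open with probability at least $\tanh J_{xy}$.

\medskip
A measure is {\em tame} on an $\ell$-box $B$ if, given the spins outside $B$, it is the free Ising measure on $B$ tilted by fields of total modulus at most $C\k(\ell)$. Its conditional density is then at most $e^{C\k(\ell)}$. Gibbs distributions are tame on every box in their volume. A {\em $v$-giant} of $B$ is a $B$-cluster with at least $(m-v)\ell^2$ sites. We always take $v\le m/100$.

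\begin{lem}{\bf(Normal boxes)}\label{normal}
For each $v$ there are $c,\eta>0$ such that, for large $\ell$ and any measure tame on the $\ell$-box $B$, each of the following fails with probability at most $e^{-c\ell^2}$.

{\rm(a)} For a given $S\subset B$, $|\sum_{x\in S}\s_x|\le m|S|+v\ell^2$.

{\rm(b)} Any $\eta\ell^2$ $B$-clusters cover at most $(m+v)\ell^2$ sites.

{\rm(c)} If $B$ has a $v$-giant of sign $\pm$, then $\pm\bar\s_B\ge m-3v$.

{\rm(d)} Fewer than $\eta\ell^2/2$ sites of $B$ have an open edge leaving $B$.

\noindent
Part {\rm(a)} also holds if some sites of $B$ are deleted.
\end{lem}
\pf For (a)--(c) it suffices to treat the free measure, since $\k(\ell)=o(\ell^2)$. Choose $h>0$ such that the infinite-volume magnetization in the field $h$ is at most $m+v/2$. By GKS, $\la\exp(h\sum_S\s_x)\ra\le\exp(h(m+v/2)|S|)$, which gives (a). Given edges violating (b), we have $\bar\s_B>m+v$ with probability at least $2^{-\eta\ell^2-1}$. So (b) follows for small $\eta$. If (c) fails, flipping all clusters other than the giant gives $|\bar\s_B|>m+v$, so (c) follows too. Given the spins, the number in (d) is a sum of independent indicators with total mean $O(\k(\ell))$.\qed

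We call $B$ {\em normal} if (b), (c), and (a) with $S=B$ hold. We call it {\em defective} if it is not normal or has no $v$-giant. By (b), a normal box has at most one giant, and this contains the giant of any sub-box with at least a quarter of its side. Suppose $p$ bounds both the free probability of having no giant and the probability of not being normal. Then, for $k$ disjoint $\ell$-boxes and the free measure on a larger box,
\begin{equation}\label{product}
P(\mbox{all $k$ boxes are defective})\le2^kp^{k/2},
\end{equation}
because at least half of them fail for the same reason.

\section{Percolation in boxes}\label{boxes}

This section shows that a giant is missing only at a cost comparable to that of an interface. We then describe the clusters in a region where the spin averages are close to $m$.

\begin{lem}{\bf(Giant lemma)}\label{giant}
For large $\ell$, the free probability that an $\ell$-box has no $v$-giant is at most $e^{-c(v)\k(\ell)}$, with $c(v)>0$. For $\a>3$ one can take $c(v)=c\sqrt v$ with $c$ independent of $v$.
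\end{lem}
\pf {\em Step 1: the probability tends to zero.} Let $\L$ be the box. Fix $\b_1\in(\b_c,\b)$, with magnetization $m_1$, and put $h_x=\b_1\sum_{y\notin\L}|x-y|^{-\a}$. For $\a>3$ let $K_{xy}$ be the indicator that $x,y$ are nearest neighbors at distance at least $\sqrt\ell$ from $\L^c$. For $\a\le3$ partition $\L$ into $t$-blocks for each scale $t\in[\sqrt\ell,\ell/2]$, and let
\[
K_{xy}=\sum_t t^{-\a}\,1\{x,y\mbox{ lie in adjacent $t$-blocks}\}.
\]
Let $\la\cdot\ra_{s,\lambda}$ have couplings $\b_1|x-y|^{-\a}+\lambda K_{xy}$ and fields $sh_x$. Fix $\lambda_0>0$ such that these couplings are at most $J_{xy}$ for $\lambda\le\lambda_0$. Put $F_\lambda(s)=\sum h_x\la\s_x\ra_{s,\lambda}/\sum h_x$.

For each $s\ge1$ we have $F_{\lambda_0}(s)-F_0(s)\to0$ as $\ell\to\infty$. Indeed, for $\a\le3$ the weights $h_x$ concentrate on sites whose distance from $\L^c$ diverges, and there $\la\s_x\ra_{s,\lambda}\to m_1$. For $\a>3$ they concentrate at bounded distance from one side, far from the corners. There $\la\s_x\ra_{s,\lambda}$ tends to the magnetization of the plus state on the half-plane $\Pi$ with fields $s\b_1\sum_{y\notin\Pi}|x-y|^{-\a}$. In both cases the lower bound is GKS, because $s\ge1$. The upper bound follows by setting all spins outside a fixed large window around $x$ equal to $+1$.

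By Lee--Yang the $F_\lambda$ form a locally bounded analytic family on ${\rm Re}\,s>0$. Vitali's theorem thus gives $F_{\lambda_0}(s)-F_0(s)\to0$ for all $s>0$. Put $d_{xy}=\la\s_x\s_y\ra_{1,\lambda}-\la\s_x\s_y\ra_{0,\lambda}\ge0$. Computing the mixed difference of the log-partition function in two ways, we get
\[
\int_0^{\lambda_0}\sum_{\{x,y\}} K_{xy}d_{xy}\,d\lambda=\sum_xh_x\int_0^1(F_{\lambda_0}-F_0)\,ds=o(\k(\ell)).
\]
For $\a\le3$ we have $\sum_t\ell t^{3-\a}\asymp\k(\ell)$. Hence there are $\lambda$ and $t$ for which the average of $d_{xy}$ over pairs in adjacent $t$-blocks is $o(t/\ell)$. For $\a>3$ this holds with $t=1$ in the box supporting $K$.

By (\ref{leb}), the ratio $\la\s_o\s_x\ra_{0,\lambda}/\la\s_o\s_x\ra_{1,\lambda}$ changes by at most $d_{xy}/m_1^4$ when $x$ is replaced by $y$. It equals $1$ at $x=o$. So $d_{ox}\le m_1^{-4}\sum_i d_{x_ix_{i+1}}$ along any chain from $o$ to $x$. Take a chain of adjacent blocks, first horizontal and then vertical, with a uniform site in each intermediate block. (If $o,x$ share a block, pass through a neighboring one.) Averaging shows that the mean of $d_{ox}$ over $o,x$ is $o(1)$. By GKS, and letting $\b_1\uparrow\b$, the free measure at $\b$ satisfies $\liminf\la\bar\s_\L^2\ra\ge m^2$.

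Let $X$ be the density of the largest cluster. Then $\la\bar\s_\L^2\ra=\ell^{-4}\la\sum_C|C|^2\ra$ is at most $(m+v)\la X\ra+o(1)$ by Lemma \ref{normal}(b), and $X\le m+v$ with high probability. As $v$ is arbitrary, $X\to m$ in probability.

{\em Step 2: $\a\le3$.} We use a standard long-range argument; cf.\ \cite{Bis}. Split $\L$ into $n\asymp c'\ell^{4-\a}$ blocks, with $c'$ small. By Step 1, all but $vn$ of them have a $v$-giant, except with probability $e^{-cn}$. Condition on the edges within the blocks. There are at most $2^n$ divisions of the giants into two classes of at least $vn$ members. For each, the probability that no open edge joins the classes is at most $\exp(-cv^2\ell^{4-\a})$. For small $c'$ the union bound shows that $\L$ has a $3v$-giant, except with probability $\exp(-c\ell^{4-\a})$. This settles $\a<3$. The logarithm for $\a=3$ is supplied in the appendix.

{\em Step 3: $\a>3$.} Split $\L$ into $n\times n$ blocks of fixed large side $b$. Call a block {\em bad} if it, or a $2b$-box of blocks containing it, is defective. Giants of adjacent good blocks are connected. By (\ref{product}), $k$ given blocks are bad with probability at most $q^k$, where $q\to0$ as $b\to\infty$.

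Let $k_i$ be the sizes of the $*$-connected components of bad blocks (diagonal neighbors allowed). Some connected set of good blocks misses at most $C\sum k_i^2$ blocks. This is because minimal separating sets are $*$-connected, and one of size $k$ cuts off at most $Ck^2$ blocks; see \cite{DP}. So if $\L$ has no $2v$-giant, then $\sum k_i^2\ge cvn^2$.

If the components with $k_i\ge\log n$ contribute half of this sum, their total size $k$ is at least $c\sqrt v\,n$. There are at most $C^k$ such families, so this has probability at most $e^{-c(v)n}$. Otherwise, for some $2^j\le\log n$, there are $k=\lceil cvn^28^{-j}\rceil$ disjoint $*$-connected bad sets of size $2^j$. This has probability at most $\binom{n^2}{k}(Cq)^{2^jk}\le e^{-k}$ for small $q$. We obtain the bound $e^{-c(v)\ell}$.

Finally, repeat this with blocks of side $\eta\ell$, defining badness with $v_0=m/100$. If no connected set of good blocks has density $1-v/4$, at least $c\sqrt v/\eta$ blocks are bad. This has probability at most $C_\eta e^{-c\sqrt v\,\ell}$. For small $\eta$, the probability that a fraction $v/4$ of the blocks has no $v/2$-giant is at most $e^{-\ell}$. Outside these two events $\L$ has a $v$-giant.\qed

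An arbitrary boundary condition can pay the price in Lemma \ref{giant}. The next lemma shows that it cannot do so without lowering the magnetization. Its proof is a version of the minimal section argument; cf.\ \cite{BIV}.

\begin{lem}{\bf(Cutting lemma)}\label{cut}
For each $v$ there are $\d>0$ and $A_0$ such that, if $B$ is the central $\ell$-box of an $A_0\ell$-box $\L$, then
\[
\sup_\omega\mu_\L^\omega(\bar\s_\L\ge m-\d,\ B\mbox{ has no $v$-giant})
\]
is negligible. For $\a>3$ one can take $A_0=2$ and $\d=c\sqrt v$.
\end{lem}
\pf Let $K$ be the set of sites of $\L$ connected to minus spins of $\L^c$. Given $K$, the other spins form a ferromagnet on $\L\setminus K$. By Lemma \ref{normal}(a) we may assume that their sum is at most $(m+\d)|\L|$. Then $\bar\s_\L\ge m-\d$ implies $|K|\le2\d|\L|$.

For integers $1\le t\le\ell/4$ let $B_t$ be $B$ enlarged by $t$ on each side. Define $K_t\subset K$ like $K$, using only paths which avoid $B_t$, and put $N_t=J(K_t\cup\L^c,B_t)$. Since $\sum_{t:\,x\notin B_t}J(x,B_t)\le C\k(\ell)/\ell$, some $t$ has
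\[
N_t\le C\d A_0^2\k(\ell)+CA_0^{2-\a}\ell^{4-\a}.
\]
For suitable $A_0$ and $\d$, of the stated form when $\a>3$, this is at most $c(v)\k(\ell)/4$. Given $K_t$, the remaining spins form a ferromagnet perturbed by negative fields of total size at most $N_t$. So $B$ has no giant with conditional probability at most $e^{2N_t-c(v)\k(\ell)}$. Now sum over $t$.\qed

\begin{lem}{\bf(No long minus paths)}\label{paths}
Let $R=10L^2$, $W=R^{\a+2}$ and $\L\supset\B(x,3W)$. The following event has negligible $\mu_\L^\omega$-probability in $L$, uniformly in $\omega$: all $L$-boxes in $\B(x,3W)$ have $\bar\s\ge m/2$, and an open path of minus spins with steps of length at most $R$ leads from $x$ to distance $W$.
\end{lem}
\pf Retain only the edges of length at most $R$. The joint weight is then $\exp(\sum_{|u-y|>R}J_{uy}\s_u\s_y)$ times a factor $e^{2J}-1$ for each open edge. On our event, summing over $L$-boxes gives
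\[
\sum_{y:\,|y-u|>R}J_{uy}\s_y\ge cR^{2-\a}-CLR^{1-\a}-CW^{2-\a}\ge c'R^{2-\a}\qquad(u\in\B(x,W)).
\]
Let $S_j$ be the part in $\B(x,jR)$ of the cluster of $x$ within $\B(x,W+R)$. These sets increase strictly for $j\le W/R$ and have at most $CW^2$ sites. So for some first $j$ the set $S'=S_{j+1}\setminus S_j$ has $1\le|S'|\le R^{-\a}|S_j|$.

Close all edges at $S'$ and flip $S_j$. The flip multiplies the weight by at least $\exp(cR^{2-\a}|S_j|)\ge\exp(cR^2|S'|)$. The original configuration is determined by its image, the set $S'$ and the edges that were closed. Summing over these edges costs a factor $C^{|S'|}$. The probability is therefore at most $\sum_{k\ge1}(CW^2e^{-cR^2})^k$.\qed

\section{Decay of correlations in a corridor}\label{decay}

Put $\theta=\min(\a-2,1)/20$ and $\zeta=5\theta$. A small $\e\le\theta/\a$, depending only on $\a$, will be chosen in Lemma \ref{cov}; put $\e'=\e/(4\a+8)$. Three large constants $A$, $M$, $s_0$ will be chosen in this order. Unless stated otherwise, $v=m^2/100$.

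Take a bounded region $D\subset\R^2$, a dyadic grid, and a function $\rho:\R^2\to[s_0,\infty)$ with Lipschitz constant $1/A$. The {\em tiles} are the maximal dyadic boxes $Q$ with side $s_Q\le\min_Q\rho$. They partition the plane, and $s_Q\le\rho\le3s_Q$ on $Q$. Let $V$ be the union of the tiles with $\dist(Q,\partial D)\le s_Q/2$, and let $I$ and $O$ be the remaining sites inside and outside $D$. Sites of $V$ are within distance $2\rho$ of $\partial D$, and all other sites are at distance at least $\rho/6$ from it. In particular,
\begin{equation}\label{width}
|x-y|\ge(\rho(x)+\rho(y))/6\qquad(x\in I,\ y\in O).
\end{equation}
The tiles of $V$ with $s_Q\le4s_0$ form the {\em core}; its other tiles are {\em proper}. We speak of a {\em corridor} if
\begin{itemize}
\item[(C1)] $\sum_{Q\subset V}s_Q^{-\zeta}\le M$;
\item[(C2)] each proper tile $Q$ is within distance $100s_Q$ of $V^c$, and for $\a>3$ one of its sides borders on $V^c$.
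\end{itemize}

Cut every tile into {\em cells} whose side $L$ is the largest power of $2$ not exceeding $s_Q^{\e'}$. An edge is {\em short} if the cells of its ends, of sides $L$ and $L'$, are within distance $\min(L,L')^2$. A proper tile $Q$ is a {\em plus tile} if the following holds within distance $\sqrt A\,s_Q$ of it.
\begin{itemize}
\item[(K1)] Each cell has $\bar\s\ge m/2$ and a plus giant. The giants of two touching cells are connected within a $4L$-box containing both, where $L$ is the smaller side.
\item[(K2)] In each cell at most $mL^2/4$ minus spins are connected to the outside of the cell.
\item[(K3)] Open paths of short edges and minus spins have diameter less than $s_Q^\e/10$.
\end{itemize}
Minus tiles are defined symmetrically. The corridor is {\em clean} if every proper tile is a plus or a minus tile.

The spins in $I\cup O$ exert fields of both signs on $V$. We correct this by freezing some further spins. Let $T_I$ be the union of the cells of $V$ containing a site $x$ with $\dist(x,I)\le\rho(x)^\e$. Let $F_I$ consist of $I$ and all sites joined to $I$ by open short edges within $I\cup T_I$. Define $T_O$ and $F_O$ likewise. The sites of $F_I\cup F_O$ are {\em frozen}, and the others are {\em free}. A closed edge has weight $e^{-J_{xy}}$ whatever its spins. Hence, given the frozen sites and their spins, the free spins form an Ising model with fields $f_x+g_x$. Here $f_x=\sum_{y\in F_I}J_{xy}\s_y$, with short edges omitted if $x\in T_I$, and $g_x$ is the same sum for $O$.

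\begin{lem}{\bf(Positive fields)}\label{fields}
If $A$ and $s_0$ are large and $x$ is a free site of a plus tile $Q$, then $h_x=f_x+g_x$ satisfies
\begin{equation}\label{field}
h_x\ge c\,(\dist(x,V^c)+\rho(x)^\e)^{2-\a}.
\end{equation}
This remains true after adding an error $O(s_Q^{1-\a})$ and the field of arbitrary spins in $[-1,1]$ beyond distance $\sqrt A\,s_Q/2$.
\end{lem}
\pf Write $s=s_Q$ and consider the cells within distance $\sqrt A\,s/2$. Call one {\em deep} if its distance from $V^c$ exceeds $s^\e/2$. By (K3), a deep cell contains no frozen minus spin. If a cell of $V$ is not deep, its giant is frozen: apply (K1) along a shortest segment to $V^c$. By (K1) and (K2), the frozen spins of every cell which is not deep have sum at least $mL^2/2$.

If $x\in T_I\cup T_O$, the short edges at $x$ are omitted. Otherwise they all lead to deep cells. On each remaining cell, $J_{xy}$ varies by a factor $1+O(1/L)$. So every cell contributes a nonnegative amount to $h_x$. A tile of $V^c$ nearest to $x$ contributes at least $c(\dist(x,V^c)+L^2)^{2-\a}$, which is at least $c's^{2-\a}$ by (C2). These constants do not depend on $A$. The distant spins contribute at most $C(\sqrt A\,s)^{2-\a}$ in modulus.\qed

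We can now use ferromagnetic tools in the corridor. Let $Q^\circ$ be the set of sites of $Q$ at distance more than $4s_Q^\e$ from $Q^c$.

\begin{lem}{\bf(Covariance lemma)}\label{cov}
Take a family of proper tiles of a corridor. Let $G$ be a ferromagnet with couplings $J$ on a set of sites within distance $1$ of these tiles. Suppose that $G$ contains each $Q^\circ$, is tame on all boxes in $Q^\circ$, and has fields obeying {\rm(\ref{field})}. If $\e$ is small enough, then
\[
\la\s_x;\s_y\ra_G\le C(M)\,(\rho(y)+|x-y|)^\theta\,[x-y]^{-\a},
\]
where $C(M)$ does not depend on $s_0$.
\end{lem}
\pf Put $R=\rho(y)+|x-y|$, which we may assume large in terms of $M$. Put $N=R^{2\a/(\a-2)}$ and $\B=\B(y,N)$. Choose a scale $w\asymp N^\e$ with $w>4(2N)^\e$, and let
\[
\ell=w^{2\a/(\a-2)},\qquad j=\lceil\ell^{3\a}\rceil,\qquad k=(jw)^{4\a}.
\]
We write $N_*$ for bounds of the form $N^{C(\a)\e}$. We choose $\e$ so small that all those occurring below are at most $R^\theta$.

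{\em Step 1: sound boxes.} Call a tile of the family {\em big} if its side is at least $(jw)^\a$. Partition each big tile near $\B$ into $w$-boxes and keep the {\em inner} ones, which do not touch its boundary. Their rows and columns are called {\em lines}. A site within distance $1$ of a big tile {\em marks} the row and column of a nearest inner box. By (C1), at most $k/2$ sites mark nothing. So a subset of $\B$ marking at most $3j$ lines has at most $k$ sites.

Let $\Ga$ be such a subset. Represent the fields by edges to a ghost vertex $\star$, and let $H$ arise from $G$ by deleting some edges at $\Ga$. An inner box is {\em sound} if it is joined to an unmarked line by a chain of adjacent inner boxes, itself included, which avoid $\Ga$. The sound boxes of a tile form a connected set. We claim that, up to negligible probability under $H$,
\begin{equation}\label{sound}
\bar\s_B\ge m-3v\quad\mbox{for every sound box $B$.}
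\end{equation}
By Lemma \ref{giant}, we may assume that all $w$-boxes within the union of the sound boxes have giants. We may also assume that no such box meets two clusters of $H$ in density $0.6m$ each, since then $\bar\s\ge1.2m$ with conditional probability at least $1/8$. Sliding the box in unit steps, we see that all these giants belong to one cluster. Its total field is at least $cw$. For $\a\le3$ this follows from $h_x\ge cs_Q^{2-\a}$. For $\a>3$ use an unmarked line within distance $4jw$ of the side given by (C2). So the cluster is positive up to negligible probability, and Lemma \ref{normal}(c) gives (\ref{sound}). In particular, each sound box contains a site $z$ with $\la\s_z\ra_H\ge m/2$.

{\em Step 2: currents.} Let $t_{uz}$ be the hyperbolic tangent of the coupling on the edge $uz$. Write $t^\xi$ for the product over an edge set $\xi$, and $Z_H$ for the sum of $t^\xi$ over the even subgraphs of $H$. Let $\P_H^{uz}$ be the product measure under which
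\begin{itemize}
\item[--] $\xi_1\subset H$ has odd degree exactly at $\{u\}\triangle\{z\}$, and weight $t^{\xi_1}/Z_H$;
\item[--] $\xi_2\subset G$ is even, with weight $t^{\xi_2}/Z_G$;
\item[--] $\xi_3\subset G$ contains each edge independently with probability $t^2$.
\end{itemize}
Its mass is $\la\s_u\s_z\ra_H\le1$. Connections now refer to $\xi=\xi_1\cup\xi_2\cup\xi_3$, whose restriction to $H$ is the trace of a double random current. Give the clusters of $\xi\cap H$ independent uniform signs $\tau$, with sign $+$ at $\star$. The switching lemma \cite{Aiz2}, \cite[Lemma 2.2]{ADS} states that $\prod_{S}\tau$ has integral $\la\s_u\s_z\prod_S\s\ra_H\la\prod_S\s\ra_G$ for every set $S$. Hence $\P_H^{uz}(\tau\in\cdot)=E[\s_u\s_z;\,\s\s'\in\cdot\,]$, where $\s,\s'$ are independent samples of $H$ and $G$. In particular,
\begin{equation}\label{trunc}
\la\s_x;\s_y\ra_G=\P_G^{xy}(y\not\leftrightarrow\star).
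\end{equation}
Moreover, for a sound box $B$,
\begin{equation}\label{dense}
\P_H^{uz}(B\not\leftrightarrow\star\mbox{ in }\xi\cap H)\le2P\Big(\sum_B\s\s'\le0\Big),
\end{equation}
and this is negligible. Indeed, (\ref{sound}) and Lemma \ref{normal}(a) with $S=\{\s'=-1\}$ give $\sum_B\s\s'\ge(m(m-3v)-5v)w^2>0$.

{\em Step 3: trails.} We explore $\xi_1$ from one of its two sources. At the current site, scan the unscanned edges in order of decreasing length, the ghost edge last, and cross the first one which lies in $\xi_1$. Stop on reaching the other source. If this {\em trail} begins with $\g$, ending at $u$, let $H_\g$ be $H$ without the scanned edges. The rest of the configuration then has the measure of Step 2 on $H_\g$, with the source moved to $u$, multiplied by
\[
\pi_H(\g)=t^\g Z_{H_\g}/Z_H .
\]
Prolonging $\g$ by an edge $uz$ multiplies $\pi_H$ by at most $t_{uz}$. When the other source is $\star$ we speak of the {\em reference trail}. It has total mass at most $1$, and begins with $\g$ with mass $\pi_H(\g)\la\s_u\ra_{H_\g}$.

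We use either $H=G$ and $\Ga_0=\emptyset$, or $H=G_{\g_0}$, where the sites $\Ga_0\subset\B$ of an earlier trail $\g_0$ mark fewer than $j$ lines. Sites of $\Ga_0$ count as visited, and soundness refers to all sites visited so far. Trails start at $x$ or $y$. A trail is {\em small} if it avoids $\star$, stays in $\B$ and marks fewer than $j$ new lines. It then has at most $k^2$ steps. A small trail is {\em ready} if its end $u$ is visited for the first time, or if some edge at $u$ longer than $k$ is unscanned.

In either case the ghost edge at $u$ is unscanned, and so are the edges of length at most $k$ from $u$ to unvisited sites. Now either $u$ marks nothing and $h_u\ge1/N_*$, or there is a sound box within distance $k$. By GKS, $\la\s_u\ra_{H_\g}\ge1/N_*$. Comparison with the reference trail gives
\begin{equation}\label{ready}
\sum_{\g\ {\rm ready}}\pi_H(\g)\le N_* .
\end{equation}
The edges by which a trail first enters its sites form a tree. So a trail which is small until it leaves $\B$ uses an edge longer than $N/2k$, and the part before that edge is ready. By (\ref{ready}), such trails have mass at most $N_*N^{2-\a}\le R^{-\a}$.

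{\em Step 4: large trails are connected to the ghost.} We show that the following event has negligible mass: the trail marks $j$ new lines without leaving $\B$, and is not connected to $\star$.

Such a trail has at least $n=\lfloor j/2\rfloor$ {\em fresh} times, at which it reaches a site $u_i$ marking a new line. At that time the new line contains a sound box within distance $Cw$ of $u_i$, and a sound box $B_i$ at distance between $2\ell$ and $3\ell$. The first gives $\la\s_{u_i}\ra_{H_\g}\ge cw^{-\a}$. Call $i<n$ {\em successful} if the next step has length at most $\ell$. For the reference trail, the conditional probability of a longer step is at most $Cw^\a\ell^{2-\a}\le1/2$. So the trails stopped at the $n$-th fresh time with fewer than $n/4$ successes have total $\pi_H$-weight at most $Cw^\a e^{-cn}$.

Let $H_i$ be the unscanned graph just after leaving $u_i$. The possible beginnings up to that moment have total $\pi_H$-weight at most $Cw^\a$. By (\ref{dense}) we may thus assume that each $B_i$ contains a site $z_i$ connected to $\star$ in $\xi\cap H_i$; take the first such site. If $i$ is successful, the edge $u_iz_i$ was scanned at that step. So it is not in $H_i$, but lies in $H_{i'}$ for all $i'<i$. Fix $\xi_1,\xi_2$ and reveal $\xi_3$ on the graphs $H_i$ in order of decreasing $i$. For each successful $i$, the edge $u_iz_i$ is in $\xi_3$ with conditional probability at least $c\ell^{-2\a}$. All these attempts fail with probability at most $\exp(-cn\ell^{-2\a})$, which is negligible.

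{\em Step 5: conclusion.} We may assume $d=|x-y|>k^2$, since otherwise $1\le N_*[x-y]^{-\a}$. By (\ref{trunc}) and Steps 3 and 4, up to an error $2R^{-\a}$ we need only count small trails from $x$ to $y$. Such a trail enters a new site $z$ by an edge $uz$ of length at least $d/k$, and its preceding part $\g$ is ready. Removing $uz$ from $\xi_1$ gives
\[
\la\s_x;\s_y\ra_G\le2R^{-\a}+\sum_{\g\ {\rm ready}}\pi_G(\g)\sum_{z\in\B\setminus\g,\ |z-u|\ge d/k}t_{uz}\,\P_{G_\g}^{zy}(y\not\leftrightarrow\star).
\]
In the last factor, explore from $y$ with $H=G_\g$. By Steps 3 and 4 again, this factor is at most $2R^{-\a}$ plus the $\pi_H$-weight of the small trails from $y$ to $z$. These are ready. By (\ref{ready}) the sum over $z$ is at most $CR^{-\a}+N_*(d/k)^{-\a}$. A final use of (\ref{ready}) gives the bound $N_*d^{-\a}$.\qed

\section{Existence of corridors}\label{exist}

Fix a unit lattice vector $e$. For a corridor and an event $E\in\F_{I\cup O}$ depending on the spins in $I\cup O$, let $E^\pm$ be the event that the configuration equal to $\s(\cdot\pm e)$ on $I$ and to $\s$ on $O$ lies in $E$. The aim of this section is the following.

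\begin{prop}{\bf(Selection of a corridor)}\label{select}
For large $A$ there is $M$ such that the following holds for all large $s_0$. For each $\mu\in\G$ and finite $\Delta$ there is a finite family of corridors with $\Delta\subset I_i$, and of events $E_i\in\F_{I_i\cup O_i}$, such that
\[
\sum_i\mu(E_i,\mbox{ corridor $i$ is clean})\ge1/2 .
\]
Each of the families $(E_i)$, $(E_i^+)$, $(E_i^-)$ is pairwise disjoint.
\end{prop}

For $\a\le3$ we first show that interfaces are flat. We count $\emptyset$ and $\R^2$ as half-planes, and write $\chi_E=2\cdot1_E-1$. A half-plane $\Pi$ {\em fits} in a region with error $\d$ if $|\sum_{x\in S}(\s_x-m\chi_\Pi(x))|\le\d$ for all squares $S$ in that region.

\begin{lem}{\bf(Flatness lemma)}\label{flat}
Let $\a\le3$ and $\d>0$. Uniformly in $\omega$ and $\L\supset\B(z,r^{3/2})$, the $\mu_\L^\omega$-probability that no half-plane fits in $\B(z,r)$ with error $\d r^2$ is negligible.
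\end{lem}
\pf Regard $\s(z+r\,\cdot)$ as a point of the unit ball of $L^\infty(\R^2)$, with the weak-$*$ topology. Call $u$ {\em unlikely} if some neighborhood of $u$ has probability at most $e^{-c\k(r)}$, for some $c>0$, all large $r$ and all $\L,\omega$. By compactness it suffices to show that every other $u$ equals $m\chi_\Pi$ for a half-plane $\Pi$. We treat $\a<3$ here and $\a=3$ in the appendix.

Lemma \ref{normal}(a) gives $|u|\le m$. Fix a box $\O\subset\R^2$ and partition it into squares of side $\eta$. In the corresponding lattice box, the density relative to the free measure is at most $e^{C(\O)\k(r)}$. By Lemma \ref{giant} and (\ref{product}), at most $C(v,\O)\eta^{\a-4}$ squares are defective, except with probability $e^{-\k(r)}$. Their area tends to zero with $\eta$, and the other squares have $|\bar\s|\ge m-3v$. Letting $\eta\to0$ and then $v\to0$, we get $u=m\chi_E$ for some set $E$.

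All edges between giants of opposite signs are closed. Condition on the edges within the squares and sum over the finitely many sign patterns. It follows that, except with probability $e^{-\k(r)}$,
\[
\sum|S|\,|S'|\,{\rm diam}(S\cup S')^{-\a}\le C(\O),
\]
the sum being over pairs of squares with giants of opposite signs. By Fatou's lemma, $\int_{E\cap\O}\int_{\O\setminus E}|x-y|^{-\a}<\infty$.

For a bounded set $X$ put
\[
\Psi(X)=\int_X\int_{X^c}\chi_E(x)\chi_E(y)\,|x-y|^{-\a}\,dx\,dy .
\]
For any finite $Y\subset\L$, flipping the spins in $Y$ shows that $\sum_{x\in Y,y\notin Y}J_{xy}\s_x\s_y\le-t$ has probability at most $e^{-2t}$. If $X$ is smooth, the kernel is integrable on $X\times X^c$. For $Y=(z+rX)\cap\Z^2$ this sum, divided by $\k(r)$, is then uniformly close to a continuous function of the profile. Hence $\Psi(X)\ge0$.

This extends to all bounded $X$ with $\int_X\int_{X^c}|x-y|^{-\a}<\infty$. Indeed, mollification and the coarea formula give smooth sets converging to $X$ along which this integral converges, and Scheff\'e's lemma applies. But $\Psi(X)$ is the change of the fractional perimeter of order $\a-2$ when $E$ is replaced by $E\triangle X$. So $E$ minimizes this perimeter in every disc. Such a set is a half-plane \cite{SV}, \cite[Theorem 1.3]{CSV}.\qed

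Call a point {\em $r$-regular} if none of the exceptional events of Lemmas \ref{normal}, \ref{cut}, \ref{paths} and (for $\a\le3$) \ref{flat} occurs within distance $10^3r$ of its nearest site, at scales between $r^{\e'/2}$ and $10^3r$. We include both signs and the finitely many parameter values used below, and in Lemma \ref{normal}(a) we let $S$ range over differences of two boxes. By a union bound,
\begin{equation}\label{reg}
\mu_\L^\omega(y\mbox{ is not $r$-regular})\ \mbox{ is negligible, uniformly in $\omega$ and }\L\supset\B(y,r^{7/4}).
\end{equation}

\begin{lem}{\bf(Purity lemma)}\label{pure}
There is $\d>0$ such that the following holds for large $r$. Let $B$ be an $\ell$-box within distance $500r$ of an $r$-regular point, with $r/100\le\ell\le100r$ and $\bar\s_B\ge m-3\d$. Then its central $\ell/2$-box has $\bar\s\ge m-3\d$. Moreover, a proper tile with $s_Q\ge r^{2/3}$ is a plus tile if its $\sqrt A\,s_Q$-neighborhood lies within distance $\ell/10$ of the center of $B$.
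\end{lem}
\pf We claim that the inequality $\bar\s\ge m-3\d$ passes from a box to its central box $B'$ of half the side, and to all boxes of a quarter of the side within $B'$. For $\a\le3$ take a half-plane fitting with relative error much smaller than $\d$. Its complement covers a fraction $O(\d)$ of the box and therefore misses $B'$, which gives the claim. For $\a>3$, Lemma \ref{cut} gives a $v'$-giant of $B'$ with $v'=C\d^2$. By Lemma \ref{normal}(a), $\bar\s_{B'}\ge m-C\d>0$. By (c) the giant is thus positive and $\bar\s_{B'}\ge m-3v'$. By (a) again, the smaller boxes have $\bar\s\ge m-16v'$, which suffices for small $\d$.

By iteration, $\bar\s\ge m-3\d$ in all boxes of side between $r^{\e'/2}$ and $\ell/4$ centered within distance $\ell/8$ of the center. For small $\d$, Lemma \ref{cut} now provides plus giants in the cells and in the $4L$-boxes of (K1), and normality links them. Lemma \ref{normal}(b) and (d) bound the number in (K2) by $2vL^2$. Lemma \ref{paths} gives (K3), since $(10L^2)^{\a+2}\le Cs_Q^{\e/2}$.\qed

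\noindent{\sl Proof of Proposition \ref{select}}. Let $n$ be a large power of $2$.

{\em Case 1: $\a\le3$.} We follow the interface from outside. Put $r_k=2^{-k}n$. At step $k$, fits have error $\d_1r_k^2$ with $\d_1$ a small constant, and regularity is defined with a much smaller constant still. All choices are made by fixed rules, and we abort if there is no fit.

Inspect the annulus $200n\le|x|\le400n$ and choose a half-plane fitting there. If its boundary misses $\B(0,10n)$, put $D=\B(0,n)$ and $\rho=n/A$. Otherwise let $o$ be the point of this line nearest to the origin. For each of the two unit vectors $\nu_0$ along the line, put $p_0=o+100n\nu_0$ and proceed as follows.

At step $k\ge1$, inspect the disc $\B(p_{k-1}+r_k\nu_{k-1},r_k/10)$ and choose a fitting half-plane. Let $p_k$ be the projection of $p_{k-1}$ onto its boundary line, and $\nu_k$ the direction of that line closer to $\nu_{k-1}$. Abort unless
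\[
|p_k-p_{k-1}|\le10^{-3}r_k,\qquad|\nu_k-\nu_{k-1}|\le10^{-3}.
\]
Stop when $r_k=As_0$. This produces two final points $p,p'$.

Take the disc with diameter $pp'$. For $r\le n$ rotate the circle $|x-p|=r$ about $p$, by an angle which for $r=r_k$ is the accumulated angle from $\nu_0$ to $\nu_k$. Interpolate linearly in $\log r$, and keep the angle constant below $As_0$. Do the same at $p'$. Let $D$ be the image of the disc, and put $\rho=s_0+\dist(\cdot,\{p,p'\})/A$.

This deformation has bi-Lipschitz constant close to $1$. So (C2) holds and $V$ has $O(A)$ tiles of each size, which gives (C1) with $M=CA$. At distance about $r_k$ from $p$, the boundary $\partial D$ lies in directions almost perpendicular to $\nu_k$, and $\nu_k$ points away from $D$. Hence everything inspected lies in $O$. Let the $E_i$ be the outcomes without abortion. They are disjoint, and $E_i^\pm=E_i$.

With probability at least $1/2$, the origin is $n$-regular and each $p_k$ which is constructed is $r_k$-regular. For $r_k^2\ge n$ this follows from (\ref{reg}) and a union bound. Otherwise condition on the history up to the step $j$ with $r_j=r_k^2$. It involves no spin in $\B(p_j,r_j/2)$, while $p_k\in\B(p_j,r_j/4)$. So (\ref{reg}) and a union bound over $O(r_k^4)$ sites apply. The sum of the errors over $k$ is small when $s_0$ is large.

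On this event there is no abortion. Indeed, some half-plane fits in $\B(p_{k-1},10r_{k-1})$, or in $\B(0,400n)$ when $k=1$. It fits in both the preceding and the current inspected region. For small $\d_1$, both chosen lines are therefore as close to its boundary as required.

A proper tile at distance $r$ from $\{p,p'\}$ has $r\ge3As_0$ and side of order $r/A$. The disc of radius $r/4$ around it lies on one side of the line which fits at scale $\min(r,n)$. So a box of side between $r/20$ and $r/10$ around the tile has $|\bar\s|\ge m-\d$. By Lemma \ref{pure} the corridor is clean. The same lemma applies directly when $D=\B(0,n)$.

{\em Case 2: $\a>3$.} Here we bound the total length of the interfaces. For a lattice corner $x$ let $B(x,s)$ be the $As$-box centered at $x$, and call it {\em mixed} if $|\bar\s|<m-\d$. Let $Y_s$ be the set of $x\in[-n,n]^2$ for which $B(x,t)$ is mixed at all scales $s<t\le n/A$. Let $N_s$ count the $s$-boxes of a fixed dyadic grid which meet $Y_s$. We claim that, for some $K=K(A)$ and all large $s_0$,
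\begin{equation}\label{length}
N_s\le Kn/s\quad\mbox{for all }s_0\le s\le n/A,
\end{equation}
except with probability $e^{-n/2}$.

This is trivial for $s=n/A$. Suppose it holds at all scales above $s$. Each counted box is a child of a box counted at the next scale, so the family at scale $s$ has at most $e^{CKn/s}$ possible values. If $N_s>Kn/s$, there are at least $cKn/(A^2s)$ well-separated members, each containing the center of a mixed $2As$-box. These boxes are disjoint, and defective for $v=\min(\d/3,m/100)$. By Lemma \ref{giant}, (\ref{product}) and tameness, the probability is at most
\[
e^{Cn}\,e^{CKn/s}\,(Cs^2e^{-cs})^{cKn/(A^2s)} .
\]
This is at most $e^{-n}$ when $s$ and $K$ exceed constants depending on $A$, and (\ref{length}) follows.

Let $D$ be an $n$-box centered at a point $z\in[-n/8,n/8]^2$, with its own dyadic grid. A lattice corner $x\in\partial D$ {\em passes} at scale $s\in(s_0,n/A]$ if the spins of $B(x,s)$ at distance more than $10s$ from $\partial D$ have a sum of modulus at least $(m-2\d)(As)^2$. The four corners of $D$ never pass. For large $A$, passing implies $|\bar\s_{B(x,s)}|\ge m-3\d$, and any other point which fails has a mixed box. Let $\ell(x)$ be the largest scale at which $x$ passes, or $s_0$ if there is none. Put
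\[
\rho(y)=\min_x\,(\ell(x)+|x-y|/A).
\]
Proper tiles are far from the corners of $D$, so (C2) holds.

The events $E_i$ will specify the function $\ell$. This involves only tests with $s\ge\ell(x)$. On the boxes of such tests $\rho\le2s$, so no spin of $V$ is inspected, and $E_i\in\F_{I_i\cup O_i}$. The $E_i^\pm$ are the preimages of the $E_i$ under the single map which replaces $\s$ by $\s(\cdot\pm e)$ on $D$. Hence they are disjoint.

Let $X_s=\{x:\ell(x)\le s\}$, and let $n_s$ count the grid segments of length $s$ in $\partial D$ which meet $X_s$. Apart from the corners, $X_s\subset Y_s$. Under (\ref{length}), a given segment meets $Y_s$ for a fraction $O(Ks/n)$ of the centers $z$. We can therefore fix $z$ such that $\sum_sn_ss^{-\zeta}\le CK$ with probability at least $0.9$. A tile of side $s$ lies within distance $3As$ of $X_{2s}$, so $V$ has at most $CAn_{2s}$ of them. We keep only these outcomes; they satisfy (C1) with $M=CAK$.

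Up to a further probability $0.1$, all points of $X_{2t}$ are $At$-regular, for all $s_0\le t\le n/A$. Indeed, $X_{2t}\subset X_{t^2}$. The latter set has $O(Mt^3)$ points and is determined by the spins at distance more than $t^2$ from $\partial D$. So (\ref{reg}) applies conditionally.

Now let $Q$ be a proper tile of side $s$, and $x\in\partial D$ one of its corners. Then $\ell(x)\ge s>s_0$, so $x$ passes at scale $\ell(x)$. Some point of $X_{2s}$ lies within distance $3As$, and it is $At$-regular for all $s\le t\le n/A$. Lemma \ref{pure} carries the bound $|\bar\s|\ge m-3\d$ from $B(x,\ell(x))$ down to $B(x,s)$, and then shows that $Q$ is a plus or a minus tile.\qed

\section{Non-coexistence of phases}\label{inv}

By Raoufi's theorem, the main theorem is a consequence of the following.

\begin{prop}{\bf(Translation invariance)}\label{invariance}
Every $\mu\in\G$ is translation invariant.
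\end{prop}
The remaining task is to bound the cost of moving the inside of a clean corridor.

\begin{lem}{\bf(Sliding lemma)}\label{slide}
If $s_0$ is large in terms of $M$, then for all $\mu\in\G$, all corridors and all $E\in\F_{I\cup O}$,
\[
\mu(E,\mbox{ the corridor is clean})\le C(M,s_0)\,\sqrt{\mu(E^+)\,\mu(E^-)} .
\]
\end{lem}
\pf {\em Step 1: reduction to partition functions.} Condition on the spins in $O$. Let $a$ denote $F_I$ together with its spins, and $b$ the same for $F_O$. The unnormalized weight of $(a,b)$ is $\phi(a)\psi(b)Z(a,b)$. Here $\phi(a)$ is the product of the Boltzmann factor within $F_I$, the probability of the required connections to $I$, and the factors $e^{-J}$ of the closed edges. The factor $\psi(b)$ is analogous, and
\[
Z(a,b)=\exp\Big(\sum_{x\in F_I,\,y\in F_O}J_{xy}\s_x\s_y\Big)\,Y(a,b),
\]
where $Y(a,b)$ is the partition function of the free spins. We may equally explore from $I\pm e$, translating $T_I$ and its short edges. The pair $(a\pm e,b)$ then has weight $\phi(a)\psi(b)Z(a\pm e,b)$. By Cauchy--Schwarz it suffices to show that
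\begin{equation}\label{goal}
Z(a+e,b)\,Z(a-e,b)\ge c(M,s_0)\,Z(a,b)^2
\end{equation}
whenever $(a,b)$ arises from a clean configuration.

The exponential factors contribute second differences of $J$, of total size at most $C\sum_{x\in F_I,y\in F_O}|x-y|^{-\a-2}$. Each segment $xy$ meets $\partial D$ in a tile $Q$ with $s_Q+\dist(x,Q)+\dist(y,Q)\le C|x-y|$. So the sum is at most $C\sum_Qs_Q^{2-\a}\le CM$. Put $Y_{ij}=Y(a+ie,b+je)$. Since $Y(a-e,b)=Y_{01}$ and $Y_{00}=Y_{11}$, it remains to bound $\log(Y_{10}Y_{01}/Y_{00}Y_{11})$.

{\em Step 2: interpolation.} Let $\Sigma$ be $V\cup(V+e)$ without the core and its translate by $e$. Give each $x\in\Sigma$ two switches $i_x,j_x\in\{0,1\}$. Call $x$ {\em active} if $x-i_xe\notin F_I$ and $x-j_xe\notin F_O$. Active sites interact through $J$ and feel the field $f_{x-i_xe}+g_{x-j_xe}$; the other sites carry isolated spins. Let $\Phi$ be the log-partition function. By (C1) the core has at most $C(M,s_0)$ sites. Up to such a constant, $\log(Y_{10}Y_{01}/Y_{00}Y_{11})$ is therefore the corresponding mixed difference of $\Phi$ between constant switches; the isolated spins cancel. By telescoping, it is a sum over $x,y$ of mixed differences in $(i_x,j_y)$, each taken at some setting of the other switches.

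Put
\[
p_x=\big(1+\dist(x,I)/\rho(x)^\e\big)^{1-\a},\qquad q_x=\big(1+\dist(x,O)/\rho(x)^\e\big)^{1-\a}.
\]
Turning $i_x$ changes the Hamiltonian by a function $H_x$ with $|H_x|\le Cp_x$, whose oscillation in $\s_u$ is at most $Cp_x[x-u]^{-\a}$. This is immediate for $\dist(x,I)\le2\rho(x)^\e$. Farther away only the field changes, by first differences of $J$ with sum at most $C\,\dist(x,I)^{1-\a}$. Turning $j_y$ gives a function $H'_y$ obeying the same bounds with $q_y$. The mixed difference of the Hamiltonian itself is at most $Cp_xq_y[x-y]^{-\a}$. Applying (\ref{newman}) to $e^{-H_x}$ and $e^{-H'_y}$, we see that the $(x,y)$ term has modulus at most
\begin{equation}\label{term}
Cp_xq_y\Big([x-y]^{-\a}+\sum_{u,z}[x-u]^{-\a}\la\s_u;\s_z\ra[z-y]^{-\a}\Big).
\end{equation}

{\em Step 3: covariances.} Split the active sites into $U_+$ and $U_-$ according to the sign of an adjacent proper tile. By (K1), a site $u$ near a tile of side $s$ is at distance more than $\sqrt A\,s/2\ge\rho(u)$ from the opposite class.

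Fix the spins of $U_-$ at arbitrary values in $[-1,1]$. Then the model on $U_+$ satisfies the hypotheses of Lemma \ref{cov}. To check (\ref{field}) when $i_x\ne j_x$, note that by (\ref{width}) $x$ is at distance at least $c\rho(x)$ from $I$ or from $O$. Turning the corresponding switch keeps $x$ active and changes its field by $O(\rho(x)^{1-\a})$. The resulting field is that of $x$ or $x-e$ in the original model, so Lemma \ref{fields} applies. The conditional covariances are thus at most $\Ga_{xu}=C(M)\rho(u)^\theta[x-u]^{\theta-\a}$.

The conditional mean of $\s_x$ has derivative at most $\sum_u\Ga_{xu}J_{uz}$ in the spin at $z\in U_-$. The law of total covariance and (\ref{newman}) give
\[
\la\s_x;\s_y\ra\le\Ga_{xy}+\sum_{u\in U_+,\,z\in U_-}\Ga_{xu}J_{uz}\la\s_z;\s_y\ra\qquad(x\in U_+),
\]
and similarly for $x\in U_-$. Since $|u-z|\ge\rho(u)\ge s_0$, we have
\[
\sum_u\Ga_{xu}J_{uz}\le C(M)s_0^{-\theta}[x-z]^{2\theta-\a}.
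\]
As $\a-2\theta>2$, the convolution of $[\cdot]^{2\theta-\a}$ with itself is at most $C[\cdot]^{2\theta-\a}$. So the maximum $X$ of $\la\s_x;\s_y\ra\rho(y)^{-\theta}[x-y]^{\a-2\theta}$ obeys $X\le C(M)(1+s_0^{-\theta}X)$. For large $s_0$ this bounds $X$. Hence (\ref{term}) is at most $C(M)p_xq_y\rho(y)^\theta[x-y]^{2\theta-\a}$.

{\em Step 4: summation.} The sum of $p_x$, or of $q_x$, over the sites within distance $1$ of a tile $Q\subset V$ is at most $Cs_Q^{1+\e}$. Let $x$ and $y$ range in this way over tiles $Q$ and $Q'$, and let $s=\max(s_Q,s_{Q'})$. By (\ref{width}), one of $|x-y|$, $\dist(x,I)$ and $\dist(y,O)$ is at least $cs$. The first case contributes at most $Cs^{2+2\e+3\theta-\a}$. In the second case $p_x\le Cs^{1-\a+\theta}$, and summing first over $x$ gives $Cs^{2-\a+3\theta}$. The third case is symmetric. The total for $Q,Q'$ is thus at most
\[
Cs^{2-\a+5\theta}\le C(s_Qs_{Q'})^{-\zeta}.
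\]
By (C1) the sum over $Q,Q'$ is bounded in terms of $M$. This proves (\ref{goal}).\qed

\noindent{\sl Proof of Proposition \ref{invariance}}. We may assume that $\mu$ is extremal. If $\mu$ differs from its translate by $e$, the two measures are mutually singular. For each $\eta>0$ there is then an event $X$, depending on a finite set $\Delta$, with $\mu(X)\ge1-\eta$ and $\mu(\s(\cdot+e)\in X)\le\eta$. Take the corridors of Proposition \ref{select} and apply Lemma \ref{slide} to each $X\cap E_i$. By Cauchy--Schwarz and disjointness,
\[
\tfrac12-\eta\le C\sum_i\sqrt{\mu((X\cap E_i)^+)\,\mu((X\cap E_i)^-)}\le C\sqrt\eta .
\]
The constant does not depend on $\Delta$, so this is false for small $\eta$.\qed

\section{Extensions}

By compactness, the theorem has a finite-volume form which covers all boundary conditions at once. In particular, it covers Dobrushin boundary conditions of any slope.

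\begin{cor}{\bf(Arbitrary boundary conditions)}
Let $\L_n\uparrow\Z^2$ and let $\omega_n$ be arbitrary. Then there are $a_n\in[0,1]$ such that $\mu_{\L_n}^{\omega_n}(F)-a_n\mu^+(F)-(1-a_n)\mu^-(F)\to0$ for every local function $F$. If $\L_n=-\L_n$ and $\omega_n(-x)=-\omega_n(x)$ outside $\L_n$, one can take $a_n=1/2$.
\end{cor}
\pf All limit points are Gibbs measures. In the second case they are invariant under $\s\mapsto-\s(-\,\cdot)$, which exchanges $\mu^+$ and $\mu^-$.\qed

The couplings entered only through their positivity, their translation invariance and their form at large distances. So the proof also applies when their values at finitely many distances are replaced by other positive numbers. Summability alone is not enough: interface states do exist for slowly decaying couplings supported on the axes \cite[Theorem 2]{CELR}.

For $\b<\b_c$ the Gibbs measure is unique. We make no claim at $\b=\b_c$, where uniqueness is equivalent to $m=0$.

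\section{Appendix}

Here $\a=3$, and $\k=r\log r$. Let $b\asymp(\log r)^2$, and consider a box $r\O$ made of $b$-blocks. For a $\pm1$-valued function $u$ which is constant on blocks, put
\[
\JJ(u)=\sum J_{xy}\,1\{u_x=1,\ u_y=-1,\ |x-y|>2b^3\}.
\]
After rescaling by $r$, the ratio $\JJ/\k$ is a Bourgain--Brezis--Mironescu functional with a radial mollifier. By \cite{Dav,Pon1,Pon2} there is $\tau>0$ with the following two properties. Sequences with bounded $\JJ/\k$ are precompact in $L^1(\O)$, and along a sequence converging to $\chi_E$ we have $\liminf\JJ/\k\ge\tau\Per(E;\O)$. For the block approximations of a polygon $F$, $\JJ/\k\to\tau\Per(F;\O)$.

Define bad blocks as in Step 3 of Lemma \ref{giant}. By Step 2 of that lemma and (\ref{product}), the probability of more than $\k/\sqrt b$ bad blocks is at most $e^{-c\k\sqrt b}$, for any boundary condition. We discard this event throughout. Call $u$ {\em compatible} if it agrees on any two blocks whose giants are connected. We claim that under the free measure
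\begin{equation}\label{sharp}
P(\mbox{some compatible $u$ has }\JJ(u)\ge t\k)\le\exp\big(-(2(m-v)^2t-o(1))\k\big).
\end{equation}
Condition on the edges of length at most $b^3$. The giants then lie in at most $n=C\k/\sqrt b$ clusters, which can be divided into two classes in at most $2^n$ ways. For a division coming from such a $u$, the longer edges between the giants of the two classes have total coupling $J'\ge((m-v)^2t-o(1))\k$. They must all be closed. Opening them changes the number of clusters by at most $n$, so this has conditional probability at most $2^ne^{-2J'}$. Since $n=o(\k)$, (\ref{sharp}) follows.

\medskip\noindent
{\sl Completion of the proof of Lemma \ref{giant}}. If the box has no $3v$-giant, some compatible $u$ takes each sign on a fraction at least $v$ of the blocks. By compactness and the lower bound above, $\JJ(u)\ge c(v)\k$. Now apply (\ref{sharp}).\qed

\noindent{\sl Completion of the proof of Lemma \ref{flat}}. Suppose $u$ is not unlikely. The boundary condition costs at most $e^{C\k}$. By (\ref{sharp}), we may thus assume in any fixed box that the signs of the giants have bounded $\JJ/\k$. The average spin of a good block is within $3v$ of $m$ times this sign. Compactness and $v\to0$ give $u=m\chi_E$, with $E$ of locally finite perimeter.

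Let $\O_R=(-R,R)^2$, let $F$ have locally finite perimeter with $E\triangle F$ compactly contained in $\O_R$, and fix $a>0$. Constants may now depend on $R,a,E,F$, but not on $v$. Choose a polygon $F'$ with $|(F'\triangle F)\cap\O_{R+a}|\le v$ and $\Per(F';\O_{R+a})\le\Per(F;\O_{R+a})+v$. Let $\chi$ be the block approximation of $\chi_{F'}(\cdot/r)$, and $\bar\s_x$ the average spin in the block of $x$. For the concentric boxes $\L$ of blocks between $r\O_R$ and $r\O_{R+a}$, put
\[
d_\L(\s)=\sum_{x\in\L}J(x,\L^c)\,|\bar\s_x-m\chi_x| .
\]
The interaction of $\s$ with any configuration outside $\L$ differs from that of $m\chi$ by at most $d_\L(\s)+O(r\log b)$.

Suppose the profile lies in a sufficiently small neighborhood of $u$. Then the signs of the giants in $r\O_R$ have $\JJ\ge(\tau\Per(E;\O_R)-v)\k$. Since $|\bar\s|\le m+v$ on good blocks, the rescaled $\bar\s$ is also within $Cv$ of $u$ in $L^1(\O_{R+a})$. Averaging over $\L$, we find one with $d_\L\le Cv\k$. (The set $E\triangle F$ contributes only $O(r)$.)

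On the other hand, a free sample in $\L$ has, with probability at least $1/3$, no bad blocks and only plus giants. Multiplying it by $\chi$ gives a configuration with $d_\L\le Cv\k$, at an energy cost of at most $(2m^2\tau\Per(F;\O_{R+a})+Cv)\k$. Now condition on the spins outside $\L$, compare the two sets of configurations using (\ref{sharp}), and sum over $\L$. The neighborhood of $u$ has probability at most
\[
\exp\Big(\big(2m^2\tau(\Per(F;\O_{R+a})-\Per(E;\O_R))+Cv\big)\k\Big).
\]
As $u$ is not unlikely and $v$ is arbitrary, $\Per(E;\O_R)\le\Per(F;\O_{R+a})$. Letting $a\to0$, we see that $E$ minimizes the perimeter in $\O_R$ for all but countably many $R$. Hence $E$ is a half-plane \cite[Chapter 17]{Giu}.\qed

\end{document}
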